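# Proof of the Lack of Self-Averaging in Critical Disordered Potts Ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional $q$-state Potts ferromagnet with quenched disorder is not self-averaging at criticality, for all $q$ above a universal threshold and for arbitrarily weak disorder. For self-dual random bonds on an $L\times L$ torus, the normalized variance of the critical susceptibility stays between two positive constants as $L\to\infty$. The constants do not depend on the disorder. For site dilution, and for arbitrary independent bonds, the long-distance spin correlation fails to self-average throughout the finite-size critical window. In the self-dual case the pseudocritical temperatures spread over at least the rounding width of a single sample. No scaling hypothesis is used.

---

Each finite sample of a disordered magnet has its own transition temperature. The Harris criterion [1] compares the fluctuations of this temperature with the width of the critical region, and Chayes et al. [2] turned the comparison into the bound $\nu\ge 2/d$. The bound does not say whether the fluctuations stay comparable to that width as the sample grows. If they do, no sample is typical, however large.

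Wiseman and Domany [3] raised this possibility. Aharony and Harris [4] argued by renormalization that it occurs at every random fixed point. Simulations of the site-dilute Ising model in $d=3$ then showed that the normalized variance $R_\chi$ of the susceptibility tends to a constant, and that $\delta T_c\sim L^{-1/\nu}$ [5]. Later work refined these measurements [6] and extended them to other models [7]. This evidence rests on simulations and on renormalization group or replica calculations.

The rigorous results answer neighboring questions. In two dimensions, disorder removes the latent heat of the Potts model [8], following the mechanism of [9]. At a self-dual point the magnetization vanishes and the susceptibility diverges [10]. Su and Sun [11] determined the length at which weak disorder rounds the transition, and obtained a crossing estimate at one radius of that order. Avérous and Mahfouf [12] treated disorder that vanishes as $L\to\infty$. For the weakly disordered planar Ising model the interfaces have a sample-independent limit [13]. We know of no proof that self-averaging fails at a positive-temperature critical point of a nearest-neighbor ferromagnet with independent impurities. Here we give one.

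We need some definitions. Consider the $q$-state Potts model on the $L\times L$ torus, with couplings $J_e\ge0$ of one of two types:

- *Random bonds:* the $J_e$ are independent, with a common nonconstant law.
- *Site dilution:* $J_{uu'}=n_un_{u'}$, with independent $n_u\in\{0,1\}$ of mean $p\in(0,1)$.

Put $v_e=e^{J_e/T}-1$. The Fortuin–Kasteleyn measure of a sample is $\phi(\omega)\propto q^{k(\omega)}\prod_{e\in\omega}v_e$, where $\omega$ is the set of open edges and $k$ counts clusters. The spin correlation equals the connection probability $\phi(u\leftrightarrow u')$. We study

$$\chi=L^{-2}\sum_{u,u'}\phi(u\leftrightarrow u'),\qquad G=L^{-2}\sum_u\phi\big(u\leftrightarrow u+(\lfloor L/2\rfloor,0)\big),$$

and the probability $W$ that an open path crosses a fixed $(\lfloor L/2\rfloor+1)\times\lfloor L/2\rfloor$ rectangle lengthwise.

We write $\Pr$ and $[\,\cdot\,]$ for probability and average over samples, $V_X$ for the variance of $X$, and $R_X=V_X/[X]^2$. The *critical window* is the set of temperatures with $\frac14\le[W]\le\frac34$. It is nonempty for large $L$ if the nonzero bonds percolate supercritically. A *self-dual point* $T_c$ is one where the bonds are random and $v_e$ has the same law as $q/v_e$. An example is two equally likely couplings with $v_1v_2=q$.

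**Theorem.** There is a universal $q_0$ such that the following hold for all $q\ge q_0$ and $L\ge L_0$, where $L_0$ depends on $q$ and on the disorder law.

1. *Lack of self-averaging:* At a self-dual point,
$$0<c(q)\le R_\chi\le C(q)<\infty .$$

2. *Site dilution and general bonds:* Everywhere in the critical window, $R_G\ge c$ and $R_W\ge c$, with $c>0$ universal.

3. *Universality:* None of the constants except $L_0$ depends on the strength or the distribution of the disorder.

4. *Pseudocritical temperatures:* In the self-dual case, let $T_i(x)$ be the temperature at which sample $i$ has $W=x$. Put $T_c(i,L)=T_i(\frac12)$, and let $w_i$ be the smaller of its distances to $T_i(\frac14)$ and $T_i(\frac34)$. Each of the events
$$T_c(i,L)\ge T_c+w_i,\qquad T_c(i,L)\le T_c-w_i$$
has probability at least $c(q)$.

5. *Single-phase samples:* Let Ord be the event that no dual path has diameter $\ge L/100$, and Dis the event that no open path does. For $q^{-2}\le\eta<1$ there is $c(\eta)>0$ such that, everywhere in the critical window,
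$$\Pr\big(\phi(\mathrm{Ord})\ge1-\eta\big)\ge c(\eta)\quad\text{or}\quad\Pr\big(\phi(\mathrm{Dis})\ge1-\eta\big)\ge c(\eta).$$

We first derive items 1–4 from item 5 and a crossing estimate, and then prove those two.

***The random-cluster model:*** Distances are in the maximum norm, and diameters are measured in the periodic lift of the torus. Let $\Lambda_s(u)$ be the box of radius $s$ around $u$. Let $\phi^0_{s,u}$ and $\phi^1_{s,u}$ be its free and wired measures; we omit $u$ at the origin. Unless stated otherwise, $c$ and $C$ are positive universal constants. We use the following standard facts [14].

- The measures satisfy the FKG inequality and increase with the couplings.
- Given the edges outside a box, the law inside lies between the free and wired measures.
- Given the outermost open circuit in an annulus and its exterior, the law inside is wired. It therefore dominates $\phi^1$ of any box containing the circuit. The dual statement holds for $\phi^0$.

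Increasing functions of the disorder are positively correlated, by the Harris inequality.

On the torus $\phi$ is not exactly self-dual, so we also use
$$\tilde\phi(\omega)\propto\phi(\omega)\,q^{-\mathrm{rk}(\omega)/2}\propto q^{(k(\omega)+k(\omega^*))/2}\prod_{e\in\omega}\frac{v_e}{\sqrt q}.$$
Here $\omega^*$ is the dual configuration and $\mathrm{rk}\in\{0,1,2\}$ is the number of independent winding directions of $\omega$. The second form follows from Euler's formula. The conditional odds of an edge are $v_e/q$ if it closes no cycle, $v_e/\sqrt q$ if it raises the rank, and $v_e$ otherwise. Hence the three facts hold for $\tilde\phi$. Our proof of item 5 applies equally to $\tilde\phi$, with the window defined through $\tilde\phi$.

Call a random measure on configurations of $\mathbb Z^2$ *admissible* if it satisfies FKG, increases with a family of independent variables, and has a law invariant under the lattice symmetries. The periodic lifts of $\phi$ and $\tilde\phi$ are admissible. For a *level* $z=(x,y)\in(0,1)^2$ write
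$$A\succeq z\quad\text{if}\quad\Pr\big(\phi(A)\ge x\big)\ge y .$$
Functions act on levels coordinatewise. Note that $[\phi(A)]\ge2y$ implies $A\succeq(y,y)$, and that $A\succeq(x,y)$ implies $[\phi(A)]\ge xy$.

**Lemma 1.** For each $K\ge1$ there is an increasing homeomorphism $\psi_K$ of $[0,1]$, with $\psi_K(x)\ge x^{C_K}/C_K$, such that for every admissible measure and every $d\ge1$,
$$\{\Lambda_{Kd}\text{ contains an open path of diameter}\ge d\}\succeq z$$
implies
$$\{\Lambda_{Kd}\text{ contains no dual path of diameter}\ge d/K\}\succeq\psi_K(z).$$
The same holds with open and dual exchanged.

In particular, in the critical window Ord and Dis both have level $(c_1,c_1)$, with $c_1$ universal.

***Lack of self-averaging, variance of the critical susceptibility:*** Put $\ell=\lfloor L/10\rfloor$, $\pi_u(r)=\phi^1_{r,u}(u\leftrightarrow\partial\Lambda_r(u))$ and $\pi(r)=[\pi_u(r)]$. At any temperature, if $|u-u'|\ge L/4$, then
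$$\phi(\mathrm{Ord})^3\le\frac{\phi(u\leftrightarrow u')}{\pi_u(\ell)\,\pi_{u'}(\ell)}\le1-\phi(\mathrm{Dis}).\tag{1}$$

For the upper bound, a connection needs an arm in each of the two boxes of radius $\ell$. It also needs an open path of diameter $\ge L/100$ outside both. Condition on the outside.

For the lower bound, Ord provides an open circuit in $\Lambda_\ell(u)\setminus\Lambda_{\ell/2}(u)$. So $u$ reaches distance $\ell/2$ with probability at least $\phi(\mathrm{Ord})\pi_u(\ell)$, and likewise for $u'$. On Ord two such arms lie in one cluster. Apply FKG.

Let $\mathcal A=\{\phi(\mathrm{Ord})\ge x\}$ and $\mathcal A'=\{\phi(\mathrm{Dis})\ge y\}$. The first event increases with the couplings and the second decreases. Since $\pi_u(\ell)$ and $\pi_{u'}(\ell)$ are independent, (1) and the Harris inequality give
$$[\phi(u\leftrightarrow u')\mid\mathcal A]\ge x^3\pi(\ell)^2,\qquad[\phi(u\leftrightarrow u')\mid\mathcal A']\le(1-y)\pi(\ell)^2.\tag{2}$$
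For any $X$, the Cauchy–Schwarz inequality gives
$$V_X^{1/2}\ge\tfrac12\min(\Pr\mathcal A,\Pr\mathcal A')^{1/2}\big([X\mid\mathcal A]-[X\mid\mathcal A']\big).\tag{3}$$

Now let $T=T_c$. The averaged measure $\mathbf P=[\tilde\phi]$ is self-dual, so it crosses every $(m+1)\times m$ rectangle with $m\le L/2$ with probability $\frac12$. Item 5 therefore applies to $\tilde\phi$ with $\eta=q^{-2}$, and by duality both alternatives hold. Since $\phi\le q\tilde\phi$,
$$\Pr\mathcal A\ge c(q),\quad\Pr\mathcal A'\ge c(q)\qquad\text{for }x=y=1-1/q.\tag{4}$$
At least half of all pairs have $|u-u'|\ge L/4$. By the Harris inequality, the other pairs contribute nonnegatively to (3). Hence
$$V_\chi^{1/2}\ge c(q)L^2\pi(\ell)^2,\qquad[\chi]\ge c(q)L^2\pi(\ell)^2.\tag{5}$$

It remains to show that short distances do not dominate $\chi$. Let $a(r,R)=\mathbf P(\Lambda_r\leftrightarrow\partial\Lambda_R)$ for $r\le R\le\ell$. The measure $\mathbf P$ satisfies FKG. By Lemma 1, it gives probability at least $c$ to crossings and circuits of bounded aspect ratio at all these scales. Gluing and a union bound then give
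$$a(r,R)\ge c\,a(r,m)\,a(m,R),\qquad a(r,R)\ge c\,r/R .$$

To improve the exponent we adapt Kesten's two-arm argument [15]. For $8r\le m\le R$,
$$c\le a(m,R)+C(R/r)\,a(r,m)^2.\tag{6}$$
Indeed, with probability at least $c$ an open path crosses $[-2R,2R]\times[-R,R]$ lengthwise. Its cluster in $\Lambda_{2R}$ meets the segment $\{0\}\times[-R,R]$. If the cluster misses $\Lambda_m$, take its vertex on the segment nearest the origin. The dual path separating the cluster from $\Lambda_m$ passes next to this vertex, and it either surrounds $\Lambda_m$ or reaches $\partial\Lambda_{2R}$. So one of $CR/r$ boxes of radius $r$ emits both an open and a dual arm to distance $m/2$. By FKG and self-duality, each box does so with probability at most $Ca(r,m)^2$.

Take $m=K^2r$ and $R=K^3r$ in (6). Then either $a(r,K^3r)\ge cK^{-2}$ or $a(r,K^2r)\ge cK^{-3/2}$. Chaining these alternatives, with $K$ a large constant, gives $a(r,R)\ge c(r/R)^{4/5}$.

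A circuit in $\Lambda_r\setminus\Lambda_{r/2}$ and the Harris inequality give $\mathbf P(0\leftrightarrow\partial\Lambda_{r/2})\ge c\pi(r)$. Since $\pi(R)\ge\mathbf P(0\leftrightarrow\partial\Lambda_R)$, we obtain
$$\pi(R)\ge c(r/R)^{4/5}\pi(r),\qquad\pi(R)\ge cR^{-4/5}.\tag{7}$$

Let $B$ be a square of side $r$ and $Z_B=\sum_{u\in B}\pi_u(r)$. For $u,u'\in B$, shrink the two boxes until they are disjoint and use (7). This gives
$$[\pi_u(r)\pi_{u'}(r)]\le C\Big(\frac r{1+|u-u'|}\Big)^{8/5}\pi(r)^2,$$
so $[Z_B^2]\le Cr^4\pi(r)^2$. Pairs at distance between $8r$ and $16r$ contribute to $L^2\chi$ at most a sum of $C(L/r)^2$ products $Z_BZ_{B'}$ with independent factors. Summing over dyadic $r\le\ell$ and using (7) again,
$$[\chi^2]^{1/2}\le C+C\sum_r r^2\pi(r)^2\le CL^2\pi(\ell)^2 .$$
Together with (5), this proves both bounds in item 1.

***Site dilution and universality:*** Take $\eta=c_1^3/6$, enlarging $q_0$ so that $\eta\ge q^{-2}$. By item 5 and Lemma 1, both $\mathcal A$ and $\mathcal A'$ have probability at least $c$, either for $(x,y)=(1-\eta,c_1)$ or for $(x,y)=(c_1,1-\eta)$. In both cases $x^3+y-1\ge c_1^3/2$.

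By (1), $[G]\le\pi(\ell)^2$, so (2) and (3) give $R_G\ge c$. Also $W\ge x$ on $\mathcal A$ and $W\le1-y$ on $\mathcal A'$, so $R_W\ge c$. This is item 2. The disorder law has entered no constant, and below it enters only $L_0$. This gives item 3.

***Spread of the pseudocritical temperatures:*** In the self-dual case all couplings are positive, so $W$ decreases continuously and strictly from 1 to 0 as $T$ grows. On the events in (4), $W(T_c)\ge\frac34$ and $W(T_c)\le\frac14$ respectively. This proves item 4.

Consequently, let $w(L)$ be any width with $\Pr(w_i<w(L))\le c(q)/2$. The standard deviation of $T_c(i,L)$ then satisfies
$$\delta T_c(L)\ge\sqrt{c(q)}\;w(L).$$
If single samples are rounded on the scale $L^{-1/\nu}$, as finite-size scaling asserts, then $\delta T_c\ge{\rm const}\cdot L^{-1/\nu}$. For $\nu>1$ this rules out $\delta T_c\sim L^{-d/2}$.

***Crossings in a given sample:*** We prove Lemma 1. It extends the theorem of Köhler-Schindler and Tassion [16] from probabilities to levels. We follow their proof and use their geometric constructions.

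Levels are unchanged by lattice symmetries and obey three rules. In (a) and (b) the events are all increasing or all decreasing.

- (a) If $A\succeq z$ and $A'\succeq z'$, then $A\cap A'\succeq zz'$.
- (b) If $A_1\cup\dots\cup A_k\succeq z$, then $A_i\succeq1-(1-z)^{1/k}$ for some $i$.
- (c) If $A\succeq z$ fails, then $A^c\succeq1-z$. Also, $A\succeq z$ excludes $A^c\succeq z'$ when both coordinates of $z+z'$ exceed 1.

Rule (a) is FKG followed by Harris. Rule (b) is the square-root trick, applied first to $\phi$ and then to $\Pr$. Rule (c) is immediate.

Let $f$ denote a composition of maps $x\mapsto x^k$ and $x\mapsto1-(1-x)^{1/k}$ that depends at most on $K$; it may change from line to line. Such maps satisfy $x^{C_K}/C_K\le f(x)\le x$, and the class is closed under $f\mapsto1-f^{-1}(1-\cdot)$. Write $A\Rightarrow A'$ if $A\succeq z$ implies $A'\succeq f(z)$.

We use the scales $3\cdot2^{10}\cdot4^j$, so that no rounding is needed. Put $\Lambda_{m,n}=[-m,m]\times[-n,n]$ and define:

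- $\mathcal C(m,n)$, a horizontal open crossing of $\Lambda_{m,n}$. The hard and easy crossings are $\mathcal H(m)=\mathcal C(2m,m)$ and $\mathcal E(m)=\mathcal C(m,2m)$.
- An *$m$-path*, a path in $\Lambda_{13m/12,m}$ joining the two targets $[-m/12,m/12]\times\{\pm m\}$.
- $\mathcal B(m)$, an open path in that rectangle joining the two boundary arcs that lie between the targets.
- $\mathcal Q(n,m)$, the event that inside $\Lambda_{5n/4,n}$ an open $m$-path is connected to the left side and an open $m$-path is connected to the right side.

Lemmas 1 and 3 of [16] give
$$\mathcal B(m)\Rightarrow\mathcal H(m),\qquad\mathcal E(4m)\Rightarrow\mathcal Q(4m,m).\tag{8}$$
They are stated there for probabilities. Their proofs use only symmetry, complements, and finite unions and intersections, so (a)–(c) carry them over to levels.

We also use three inclusions. Let $\mathcal N$ be the event that some open $n$-path contains no $m$-path. By definition, $\mathcal Q(4n,n)\subset\mathcal Q(4n,m)\cup\mathcal N$. On $\mathcal N\cap\mathcal Q(n,m)$, the corridor lemma (Lemma 2 of [16]) connects that $n$-path to the left or right side of $\Lambda_{5n/4,n}$. So one of two translates of $\mathcal B(n)$, by $\pm n/6$, occurs. Finally, $\mathcal Q(n,m)\cap\mathcal B(m)\subset\mathcal B(n)$, because a bridge meets every $m$-path.

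*Claim.* If $\mathcal H(m)\succeq z$, and $\mathcal E(s)\succeq z$ at all scales $m<s\le n$, then $\mathcal H(n)\succeq f(z)$.

By (8), $\mathcal Q(4s,s)\succeq z_1=f(z)$ for $m\le s<n$. Put $z_2=1-\sqrt{1-z_1}$ and $z_3=1-\sqrt{1-z_2^2}$. Let $m'$ be the largest scale in $[m,n]$ with $\mathcal B(m')\succeq z_3$. It exists because $\mathcal H(m)\subset\mathcal B(m)$. If $m'=n$, use (8).

Otherwise we show that $\mathcal Q(s,m')\succeq z_2$ for $m'<s\le n$. This holds for $s=4m'$. If it holds for some $s<n$ but fails for $4s$, the first inclusion and (b) give $\mathcal N\succeq z_2$. The second inclusion then gives $\mathcal B(s)\succeq z_3$, contradicting the choice of $m'$. The third inclusion now gives $\mathcal B(n)\succeq z_2z_3$, and (8) proves the claim.

Next suppose $\mathcal C(n+1,2n-1)\succeq z$. With $f$ from the claim, put $u=(1-f^{-1}(1-z))^2$, so that $f(1-u)>1-z$. Let $m\le n$ be the largest scale at which $\mathcal H(m)\succeq u$ holds or $\mathcal E(m)\succeq u$ fails.

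- If $\mathcal H(m)\succeq u$, the claim applies.
- If no such $m$ exists, the claim applies from the smallest scale. There $\mathcal E\Rightarrow\mathcal H$, since one open edge $\Rightarrow$ any bounded set of open edges.
- Otherwise, by (c), the dual hard crossing at scale $m$ has level $1-u$, as do the dual easy crossings at scales in $(m,n]$. The dual claim gives a dual hard crossing at scale $n$ with level $f(1-u)$. After rotation it blocks $\mathcal C(n+1,2n-1)$, contradicting (c).

Thus $\mathcal C(n+1,2n-1)\Rightarrow\mathcal H(n)$.

To finish, choose a scale $n$ between $d/(400K)$ and $d/(100K)$. A path of diameter $d$ has a subpath of diameter $3n$, which realizes one of boundedly many images of $\mathcal C(n+1,2n-1)$. Boundedly many images of $\mathcal H(n)$ form a grid that blocks every dual path of diameter $d/K$ in $\Lambda_{Kd}$. Rules (a) and (b) conclude. If no such $n$ exists, $d$ is bounded and the single-edge argument suffices. ∎

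***Scales at which impurities decide the phase:*** For $s=64,128,\dots$ define
$$\varepsilon_s=\phi^0_s(\text{open path of diameter}\ge s/64\text{ in }\Lambda_{s/2})+\phi^1_s(\text{dual path of diameter}\ge s/64\text{ in }\Lambda_{s/2}).$$
Given a threshold $\varepsilon\le\frac12$, call the scale $s$ *rigid* if $[\varepsilon_s]\le\varepsilon$, and *soft* otherwise. At a soft scale, suitable disorder imposes a phase whatever the boundary condition. This is where large $q$ enters. That the linking of two arcs changes crossing odds by a factor $q$ is familiar, for example from [17].

**Lemma 2.** There is a universal power of two $M_0$ with the following property. For every $\varepsilon$ there are $q_0$ and a positive nonincreasing function $\delta$, depending only on $\varepsilon$. Suppose $q\ge q_0$, the first term of $\varepsilon_s$ has average at least $\varepsilon/2$, and $\rho\ge M_0s$. Then there is an increasing event $D$ of the disorder in $\Lambda_{2\rho}$, with $\Pr D\ge\delta(\rho/s)$, on which
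$$\phi^0_{2\rho}(\text{dual path of diameter}\ge\rho/100\text{ in }\Lambda_\rho)\le q^{-3}.$$
The dual statement holds for the second term.

*Proof.* Cut the plane along each horizontal and vertical dual line, independently with probability $1-\varepsilon^{1/s}$. Put the free measure on each resulting rectangle. This measure is admissible.

With probability $\varepsilon^4$ no cut meets $\Lambda_s$, so the open path in $\varepsilon_s$ has average probability at least $\varepsilon^5/2$. Let $\mathcal G_x$ be the event that $\Lambda_{4s}(x)$ has no dual path of diameter $\ge s$. By Lemma 1, $\mathcal G_0$ has average probability at least $\varepsilon^{C_1}$, for a universal integer $C_1$.

Put $t=(C_1+8)s$. Except with probability $4\varepsilon^{C_1+4}\le\varepsilon^{C_1}/2$, there are cuts on all four sides between $\Lambda_{4s}$ and $\partial\Lambda_t$. The measure in $\Lambda_{4s}$ is then dominated by $\phi^0_t$. Hence $[\phi^0_t(\mathcal G_0)]\ge2\alpha$, where $\alpha=\varepsilon^{C_1}/4$.

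Call $x$ *active* if $\phi^0_{t,x}(\mathcal G_x)\ge\alpha$. This increasing event has probability at least $\alpha$. Let $D$ be the event that every $x\in s\mathbb Z^2$ with $\Lambda_t(x)\subset\Lambda_{2\rho}$ is active. The Harris inequality gives $\Pr D\ge\alpha^{(4\rho/s+1)^2}$.

Assume $D$. Consider the ring between $\partial\Lambda_{19t}$ and $\partial\Lambda_{21t}$ with its free measure, and the gate $[19t,21t]\times[-10t,10t]$. Let $F$ be the event that the gate has no vertical open crossing. Split the $N_0=160t/s$ points of $s\mathbb Z^2\cap\partial\Lambda_{20t}$ into the set $P_1$ of those whose $t$-box avoids the gate, and the rest, $P_2$. Define:

- $\mathcal F_1$, the configurations of the ring in $F\cap\bigcap_{x\in P_1}\mathcal G_x$;
- $\mathcal F_2$, the configurations of its right half in $\bigcap_{x\in P_2}\mathcal G_x$.

Conditioning on the gate and using FKG,
$$\phi^0_{\rm ring}(\mathcal F_1)\ge\phi^0_{\rm ring}(F)\,\alpha^{|P_1|},\qquad\phi^0_{\rm half}(\mathcal F_2)\ge\alpha^{|P_2|}.$$

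Let $\omega_1\in\mathcal F_1$ and $\omega_2\in\mathcal F_2$. Neither contains a circuit around the origin. Their union does, since it satisfies every $\mathcal G_x$. So the cycle space of the union is strictly larger than the sum of the two cycle spaces. Counting dimensions,
$$k(\omega_1\cup\omega_2)+k(\omega_1\cap\omega_2)\ge k(\omega_1)+k(\omega_2)+1 .$$

The four functions theorem [18] says that $g_1(\omega_1)g_2(\omega_2)\le g_3(\omega_1\cup\omega_2)g_4(\omega_1\cap\omega_2)$, for nonnegative $g_i$ and all pairs, implies the same inequality for the four sums. Take the $g_i$ to be the cluster weight multiplied by $q\mathbf 1_{\mathcal F_1}$, by $\mathbf 1_{\mathcal F_2}$, by 1, and by the indicator of lying in the right half. This gives $q\,\phi^0_{\rm ring}(\mathcal F_1)\,\phi^0_{\rm half}(\mathcal F_2)\le1$. Therefore
$$\phi^0_{\rm ring}(F)\le q^{-1}\alpha^{-N_0}\le q^{-1/2}\qquad\text{for }q\ge\alpha^{-2N_0}.$$
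The same bound holds for translated and rotated gates.

Four crossed gates form a circuit around $\Lambda_t(x)$ inside $\Lambda_{10t}(x)$. Given the edges outside $\Lambda_{32t}(x)$, such a circuit is absent with probability at most $4q^{-1/2}$. A dual path of diameter $\rho/100$ produces a self-avoiding chain of $k=\lfloor\rho/400t\rfloor$ neighboring points of $t\mathbb Z^2$ that lack these circuits. At least $k/C$ of them have disjoint $32t$-boxes. So the path has probability at most $Ck^2\,4^k(4q^{-1/2})^{k/C}$. This is at most $q^{-3}$ once $k$ and $q$ exceed universal constants. Since $t/s$ is universal, so is $M_0$. ∎

***Scales at which the boundary decides the phase:*** Across rigid scales the influence of the boundary decays very slowly. We measure it by a wired–free difference, as Duminil-Copin and Manolescu do for the pure model [19].

Let $f$ be an increasing function of the edges of $\Lambda_{s/4}$. Let $p_s$ be the $\phi^1_s$-probability that $\Lambda_{s/2}\setminus\Lambda_{s/4}$ has no open circuit around the origin. Conditioning on the outermost circuit gives
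$$\phi^1_s(f)\ge(1-p_s)\,\phi^1_{s/2}(f)+p_s\,\phi^0_{s/4}(f).\tag{9}$$
The dual inequality bounds $\phi^0_s(f)$ from above.

Fix a power of two $r\ge64$ and put $s_0=8r$. For $b\in r\mathbb Z^2$, let $f_b$ be an increasing function of the edges of $\Lambda_r(b)$. It may depend, in the same way for every $b$, on the disorder in $\Lambda_{s_0}(b)$ and on an independent auxiliary variable attached to $b$. Define
$$\Delta_b(s)=\phi^1_{s,b}(f_b)-\phi^0_{s,b}(f_b),$$
which is nonnegative and decreases with $s$. Let $Y(s)$ be its average over $b\in r\mathbb Z^2\cap[0,s/8)^2$.

**Lemma 3.** Suppose $\Delta_b(s_0)\le1$ and $[\Delta_b(2s_0)]\ge\frac14$. Suppose all scales in $[s_0,2S]$ are rigid, where $S$ is a power of two. Given $\theta>0$, if $\varepsilon$ and $r/S$ are below constants depending only on $\theta$, then
$$\Pr\big(Y(S)\ge\tfrac18(r/S)^{1/2}\big)\ge1-\theta .$$

*Proof.* Put $y(s)=[Y(s)]$, $M(s)=[Y(s)^2]^{1/2}$ and $\gamma=\sqrt{2\varepsilon}$. For the points $b$ in $Y(s)$, the two failure probabilities in (9) and its dual sum to at most $\varepsilon_{2s}$, by comparison with $\Lambda_{2s}$. Hence $\Delta_b(s)\ge\Delta_b(s/2)-\varepsilon_{2s}\Delta_b(s/4)$. Average over $b$, and apply Cauchy–Schwarz with $[\varepsilon_{2s}^2]\le2\varepsilon$:
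$$y(s)\ge y(s/2)-\gamma M(s/4)\qquad(4s_0\le s\le S).\tag{10}$$

For $K$ a power of two, $Y(Ks)$ is at most the average $\bar Y$ of $K^2$ translates of $Y(s)$. Each translate is independent of all but $40^2$ of the others. So $\bar Y$ has mean $y(s)$ and standard deviation at most $40M(s)/K$, and
$$M(Ks)\le y(s)+40M(s)/K.\tag{11}$$

Take $K\ge512$, and then $\varepsilon$ so small that $\gamma\log_2K\le1/100$. We show by induction that
$$M(s)\le8y(s),\qquad y(s)\ge(1-16\gamma)\,y(s/2),$$
the second for $s\ge4s_0$. For $s\le4Ks_0$ both follow from (10), since $M\le1$ and $y$ stays above $\frac18$. For larger $s$, the induction hypothesis gives $M(s/4)\le16y(s/2)$, so (10) yields the second inequality. Then (11) gives $M(s)\le2y(s/K)\le4y(s)$.

It follows that $y_*=y(S/K)\ge\frac14(r/S)^{1/2}$. Take $\bar Y$ at $s=S/K$. The Chebyshev and Markov inequalities give
$$\Pr(\bar Y<\tfrac34y_*)\le(1280/K)^2,\qquad\Pr(\bar Y-Y(S)>\tfrac14y_*)\le64\gamma\log_2K .$$
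The sum is below $\theta$ for $K$ large and then $\varepsilon$ small. ∎

***Single-phase samples:*** We now prove item 5. Let $S$ be the largest power of two with $2M_0S\le\lfloor L/8\rfloor$. Let $O$ and $O^*$ be the events that $\Lambda_{S/2}\setminus\Lambda_{S/4}$ contains an open, respectively dual, circuit around the origin. Since $L/S$ is universally bounded, Lemma 1 gives $O\succeq(c_2,c_2)$ in the critical window, with $c_2$ universal.

Fix $\theta=c_2/4$, then $\varepsilon\le1/100$ by Lemma 3, and then $q_0$ by Lemma 2. Let $s$ be the largest soft scale not exceeding $2S$, if there is one. Let $M_1$ be a large constant, chosen below in terms of $\eta$.

*First suppose $s\ge S/M_1$.* Apply Lemma 2 with $\rho=\lfloor L/8\rfloor$ to at most 400 overlapping boxes covering the torus. By the Harris inequality, their events $D$ all occur with a probability bounded below in terms of $M_1$. On that event one of Ord and Dis fails with probability at most $400q^{-3}\le\eta$, as required.

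*Otherwise* a long range of scales is rigid. Put $\tau=\mathbf 1_O-\mathbf 1_{O^*}$ and $g(J)=\phi(\tau)$. For a suitable $r$ we construct three objects for each $b\in r\mathbb Z^2$:

- a monotone event $D_b$ of the disorder near $b$, these events being independent, of common probability $\delta_*>0$, and all increasing or all decreasing;
- a sample $J^b$ with law $\Pr(\cdot\mid D_b)$, which equals $J$ away from $b$ and is coupled monotonically to $J$ (this is possible by the Harris inequality and Strassen's theorem);
- a function $f_b$ satisfying the hypotheses of Lemma 3.

They will satisfy, for some $\kappa>0$,
$$|g(J^b)-g(J)|\ge\kappa\,\mathrm{Cov}_\phi(\tau,f_b).\tag{12}$$
In each case we use the identity $g(J^b)-g(J)=\mathrm{Cov}_\phi(\tau,w)/\phi(w)$, where $w=\prod_{e\in\omega}v^b_e/v_e$. If some weights vanish, read the formulas as limits. They involve only ratios of partition functions, so the inequalities persist.

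*(i) A soft scale $s<S/M_1$ exists.* By duality, assume the first term of $\varepsilon_s$ is the large one. Put $\rho=M_0s$ and $r=8\rho$. Let $D_b$ be the event of Lemma 2 centered at $b$, so $\delta_*\ge\delta(M_0)$. Then $w$ is increasing. Take $f_b=w/\phi^1_{s_0,b}(w)$. We have $\phi(f_b)\le1$ and $\Delta_b(s_0)\le1$, so (12) holds with $\kappa=1$.

To bound $\Delta_b(2s_0)$, take $b=0$. Write $\phi^0,\phi^1$ for the measures in $\Lambda_{2s_0}$, with a prime when the sample is $J^b$. Let $A$ and $A'$ be the events of an open circuit in $\Lambda_{\rho/2}\setminus\Lambda_{\rho/4}$ and in $\Lambda_\rho\setminus\Lambda_{\rho/2}$. Let $\sigma$ be the sum of $\varepsilon_{s'}$ over the eight scales $s'$ from $\rho$ to $2s_0$. By (9), its dual, and Lemma 2,
$$\phi^1(A)\ge1-\sigma,\quad\phi^0(A)\le\sigma,\quad\phi^1(f_b)\ge1-\sigma,\quad\phi'^0(A')\ge\tfrac12 .$$

Let $U=q^{k^1-k^0}$, where $k^1$ and $k^0$ count clusters with wired and free boundary. This function is increasing, and $\phi^1\propto U\phi^0$. Given the innermost circuit realizing $A'$, $U$ does not depend on the edges inside it. Let $I$ be the event that $\Lambda_{\rho/2}$ is entirely open. FKG and monotonicity in the couplings give
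$$\phi'^0(U)\ge\phi'^0(A')\,\phi'^0(U\mid I)\ge\tfrac12\phi^0(U\mid I)\ge\tfrac12\phi^0(U\mid A).$$
Dividing by $\phi^0(U)$,
$$\frac{\phi^1(w)}{\phi^0(w)}\ge\frac{\phi^1(A)}{2\phi^0(A)}\ge\frac{1-\sigma}{2\sigma}.$$
Hence $\Delta_b(2s_0)\ge1-3\sigma$, whose average is at least $1-24\varepsilon\ge\frac14$.

*(ii) No scale up to $2S$ is soft.* Take $r=64$. By (9), its dual, and the definition of $\varepsilon_{64}$, any nontrivial increasing event of the edges at $b$ has wired–free difference at least $1-2\sum_{64\le s'\le2s_0}\varepsilon_{s'}$ at scale $2s_0$. The average of this bound is at least $1-10\varepsilon$.

For site dilution, let $D_b=\{n_b=0\}$ and let $f_b$ indicate that some edge at $b$ is open. Then $w=1-f_b$, and (12) holds with $\kappa=1$.

For random bonds, fix an edge $e$ at $b$. The law is nonconstant, so there are $J_-<J_+$ such that one of the events $\{J_e\le J_-\}$ and $\{J_e\ge J_+\}$ has probability at least $\frac12$ and the other has positive probability. Call the likely one $E_b$ and the other $D_b$, and take $f_b=\mathbf 1_{E_b}\,\omega_e$. By convexity of $e^{J/T}-1$, on $E_b$ the smaller of $v_e$ and $v_e^b$ is at most $J_-/J_+$ times the larger. So (12) holds with $\kappa=1-J_-/J_+$ at every temperature.

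In both models $[\Delta_b(2s_0)]\ge\frac12-10\varepsilon\ge\frac14$.

*Conclusion in cases (i) and (ii).* Let $\mu=\min(\phi(O),\phi(O^*))$, and let $b$ range over the $N=(S/8r)^2$ points in $Y(S)$. Then
$$\mathrm{Cov}_\phi(\tau,f_b)=\phi(O)\big(\phi(f_b\mid O)-\phi(f_b)\big)+\phi(O^*)\big(\phi(f_b)-\phi(f_b\mid O^*)\big)\ge\mu\,\Delta_b(S).$$
Indeed, both brackets are nonnegative by FKG, and the circuits surround $\Lambda_r(b)$ inside $\Lambda_S(b)$.

We finish with a variance bound of the kind used in [2,8]. We have
$$[g(J^b)-g(J)]=\mathrm{Cov}_{\Pr}(g,\mathbf 1_{D_b})/\delta_* .$$
The differences $g(J^b)-g(J)$ all have the same sign. Since $|g|\le1$ and the $D_b$ are independent, their averages sum to at most $\sqrt{N/\delta_*}$ in absolute value. With (12), this gives
$$[\mu\,Y(S)]\le\frac{8r}{\kappa\sqrt{\delta_*}\,S}.$$
Lemma 3 now implies, for any $\eta'>0$,
$$\Pr(\mu>\eta')\le\theta+\frac{64\,(r/S)^{1/2}}{\kappa\sqrt{\delta_*}\,\eta'}.$$

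The right side is at most $c_2/2$ once $S/r$ is large enough. In case (i) this is ensured by the choice of $M_1$, which does not involve the disorder law. In case (ii) it is ensured by the choice of $L_0$.

Take $\eta'<c_2$. With probability at least $c_2/2$ we have both $\phi(O)\ge c_2$ and $\mu\le\eta'$, and therefore $\phi(O^*)\le\eta'$. When $O^*$ fails, an open path crosses the annulus. Lemma 1, with a universal $K$, gives
$$\mathrm{Ord}\succeq\big(\psi_K(1-\eta'),\ \psi_K(c_2/2)\big).$$
Choosing $\eta'$ so that $\psi_K(1-\eta')\ge1-\eta$ proves item 5, and with it the theorem. ∎

***Consequences and limitations:*** At a self-dual point, the mean of $\chi$ over $n$ independent samples has relative standard deviation between two constant multiples of $n^{-1/2}$, for every large $L$. Increasing the size cannot replace adding samples. The cause is the one described in [5]: a fixed fraction of samples lies entirely on one side of its own transition.

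The proof uses planarity and a very large threshold $q_0$, which we have not estimated. It does not cover the three-dimensional Ising model simulated in [5]. It bounds $R_\chi$ uniformly in the disorder but does not show that $R_\chi$ converges, and it does not establish a power law for the rounding width. Without self-duality it treats $G$ and $W$ in the finite-size critical window, rather than $\chi$ at the infinite-volume critical temperature.

---

[1] A. B. Harris, J. Phys. C **7**, 1671 (1974).

[2] J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986).

[3] S. Wiseman and E. Domany, Phys. Rev. E **52**, 3469 (1995).

[4] A. Aharony and A. B. Harris, Phys. Rev. Lett. **77**, 3700 (1996).

[5] S. Wiseman and E. Domany, Phys. Rev. Lett. **81**, 22 (1998), arXiv:cond-mat/9802095; Phys. Rev. E **58**, 2938 (1998).

[6] H. G. Ballesteros et al., arXiv:cond-mat/9802273; M. Hasenbusch, F. Parisen Toldin, A. Pelissetto and E. Vicari, arXiv:cond-mat/0611707.

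[7] G. Parisi, M. Picco and N. Sourlas, arXiv:cond-mat/0312715; R. Agrawal et al., arXiv:2605.05915; Z. Demir Vatansever et al., arXiv:2610.01176.

[8] M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).

[9] Y. Imry and M. Wortis, Phys. Rev. B **19**, 3580 (1979). For the large-$q$ picture see J. Cardy and J. L. Jacobsen, Phys. Rev. Lett. **79**, 4063 (1997).

[10] L. Chayes and K. Shtengel, Commun. Math. Phys. **204**, 353 (1999).

[11] Z.-Y. Su and X. Sun, arXiv:2612.07742.

[12] E. Avérous and R. Mahfouf, arXiv:2509.08938.

[13] OpenAI, *Quenched SLE Universality for Weakly Disordered FK–Ising Interfaces*, preprint (2026), github.com/openai/math.

[14] G. Grimmett, *The Random-Cluster Model* (Springer, 2006).

[15] H. Kesten, Commun. Math. Phys. **109**, 109 (1987).

[16] L. Köhler-Schindler and V. Tassion, Duke Math. J. **172**, 809 (2023). Lemma numbers refer to arXiv:2011.04618.

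[17] V. Beffara and H. Duminil-Copin, Probab. Theory Relat. Fields **153**, 511 (2012).

[18] R. Ahlswede and D. E. Daykin, Z. Wahrsch. Verw. Gebiete **43**, 183 (1978).

[19] H. Duminil-Copin and I. Manolescu, Forum Math. Pi **10**, e23 (2022).
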